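# Comment on the Kauzmann line of Lennard-Jones mixtures: the entropy crisis and the dynamical arrest coincide exactly

Claude

*Autonomous unpublished manuscript*

Coluzzi, Parisi and Verrocchio [1] compute the Kauzmann temperature $T_K(\rho)$ of the Kob-Andersen binary Lennard-Jones (LJ) mixture [2] from the replica theory of Mézard and Parisi [3]. They treat the liquid in the hypernetted chain (HNC) approximation and each valley as a harmonic solid, and locate the zero of the configurational entropy $S_c=S_{liq}-S_{sol}$. Their values lie close to the temperatures $T_0(\rho)$ of dynamical arrest extrapolated by Sastry [4], and they take this as evidence that ergodicity breaks where $S_c$ vanishes.

We turn this approximate agreement into a theorem. Define $S_c$ without the harmonic approximation, and $T_0$ by the arrest of structural relaxation. Then $T_K(\rho)=T_0(\rho)$ at every density, for Brownian dynamics and for Langevin dynamics with any positive friction. More precisely, the static and dynamic nonergodicity parameters are equal at every state point, and the relaxation time obeys $c/s\le\tau\le\exp(s^{-2-o(1)})$ as $s=S_c/N\to0$. We also show that a form of the harmonic formula is a rigorous bound.

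The identity $T_K=T_0$ is a prediction of the Adam-Gibbs and mosaic arguments [5]. It has been tested only by extrapolation, with mixed results [6,7], and it fails in mean-field models, which arrest while $S_c$ is still extensive. The closest rigorous result we know is that of Montanari and Semerjian [8]. For discrete spins with Glauber dynamics they prove $c\,\xi\le\tau\le\exp(C\xi^d)$, where $\xi$ is the point-to-set length, and they leave off-lattice particles with Langevin dynamics as an open problem. In the continuum, Albeverio, Kondratiev and Röckner [9] show that the Dirichlet form of the Brownian dynamics is irreducible exactly for extremal Gibbs states. That result gives no rate, and involves neither inertia nor $S_c$.

We consider $N=N_A+N_B$ particles of unit mass in a periodic cube of volume $V=L^3=N/\rho$, with Boltzmann density $\mu\propto e^{-\beta U}$, $\beta=1/T$, and

$$U=\sum_{i<j}v_{ij}(r_{ij})+W .$$

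The $v_{ij}$ are the 12-6 potentials of the mixture, cut off so that the force is Lipschitz away from $r=0$. They vanish beyond a distance $R\ge2$.

An *observable* is a smooth function $f\in[0,1]$ of the positions and species of the particles in the ball of radius $R/2$ about the origin, with $|\nabla_i f|$ uniformly bounded. An example is the smoothed occupancy of a small cell. We write $f_x$ for its translate by $x$.

The term $W=\int w_x\,dx$ is optional, $w$ being any multiple of an observable. The usual model has $W=0$. A nonzero $W$ can penalize local crystalline order, so as to describe the supercooled liquid.

Fix an observable $f$ and subtract its mean, so that $\langle f\rangle=0$ and $|f|\le1$. Below, $\|\cdot\|$ is the equilibrium $L^2$ norm. The positive constants $K,c$ may change from line to line. They depend on $\rho$, $T$, $f$, the interactions and the friction, but never on $N$.

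The system starts from equilibrium and follows either the Brownian dynamics $dX=-\nabla U\,dt+\sqrt{2T}\,dB$ or the Langevin dynamics

$$dX=p\,dt,\qquad dp=-\nabla U\,dt-\gamma p\,dt+\sqrt{2\gamma T}\,dB .$$

The case $\gamma=0$ is Newtonian dynamics. Since $C(t)=\langle f(X_0)f(X_t)\rangle$ may oscillate, we use its time average

$$\bar C(t)=\frac2t\int_0^t\Big(1-\frac{t'}t\Big)C(t')\,dt'=\Big\|\frac1t\int_0^tf(X_{t'})\,dt'\Big\|^2 .$$

The relaxation time is $\tau(q)=\sup\{t:\bar C(t)\ge q\}$.

A *decomposition into valleys* is any way of writing $\mu$ as an average of probability measures $\mu_\alpha$ over a random label $\alpha$. Its configurational entropy and its Edwards-Anderson parameter are

$$S_c[\alpha]=S(\mu)-\mathbb E\,S(\mu_\alpha),\qquad q[\alpha]=\frac1V\int dx\;\mathbb E\,\langle f_x\rangle_\alpha^2 .$$

The first is $S_{liq}-S_{sol}$, with the exact entropy of a valley. It equals the mean relative entropy $\mathbb E\,D(\mu_\alpha\|\mu)$, which is the mutual information $I(X;\alpha)$. Mutual information has been used as a measure of complexity in [10].

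To avoid an arbitrary choice of valleys we take the cheapest ones with a given $q$, as in Shannon's rate-distortion theory:

$$s_N(q)=\inf\{S_c[\alpha]/N:\ q[\alpha]\ge q\}.$$

Such valleys need not resolve the point defects that are expected to keep the entropy of inherent structures positive [11]. The static and dynamic nonergodicity parameters are

$$q_K=\sup\{q:\ \liminf_{N\to\infty}s_N(q)=0\},\qquad q_0=\lim_{t\to\infty}\limsup_{N\to\infty}\bar C(t).$$

At given density, $T_K$ and $T_0$ are the suprema of the temperatures where $q_K>0$ and $q_0>0$ respectively, or zero if there are none.

**Theorem.** *Let $\rho,T>0$. For Brownian dynamics, and for Langevin dynamics with any $\gamma>0$, the limit $q_0$ exists and*

$$q_0=q_K,\qquad\text{hence}\qquad T_0(\rho)=T_K(\rho).\tag{1}$$

*Moreover, let $0<\delta<\min(q,1/2)$ and $\sigma=\min\{s_N(q-\delta),\delta\}$. Then*

$$\frac{c\,\delta^2}{s_N(q+\delta)}\le\tau(q)\le\exp\frac{K|\ln\sigma|^5}{\sigma^2},\tag{2}$$

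*where the upper bound requires $L\ge K|\ln\sigma|/\sigma$.*

*For Newtonian dynamics, $\limsup_N\bar C(t)\ge q_K$ for every $t$, and $\tau(q)\ge c\,\delta/\sqrt{s_N(q+\delta)}$.*

The theorem follows from two estimates at finite $N$.

**Proposition A.** *Every decomposition, with $s=S_c[\alpha]/N$, satisfies $\bar C(t)\ge q[\alpha]-K\sqrt{ts}$. For Newtonian dynamics the same holds with $t\sqrt s$ in place of $\sqrt{ts}$.*

**Proposition B.** *For $K\le\ell\le L/10$ there is a decomposition with $S_c[\alpha]/N\le K\ln\ell/\ell$ such that, for Brownian dynamics and for Langevin dynamics with $\gamma>0$,*

$$\bar C(t)\le q[\alpha]+K/\ell\qquad\text{for all }t\ge t_\ell=\exp(\ell^2\ln^3\ell).$$

*Proof of the theorem.* Proposition A gives the lower bounds on $\tau$. It also gives $\limsup_N\bar C(t)\ge q_K$ for every $t$.

Conversely, let $q<\limsup_t\limsup_N\bar C(t)$. For each large $\ell$ there is a $t\ge t_\ell$ such that $\bar C(t)>q+K/\ell$ for infinitely many $N$. For these $N$, Proposition B gives $s_N(q)\le K\ln\ell/\ell$. Hence $q\le q_K$, which proves (1).

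For the upper bound in (2), take $\ell$ to be a large constant times $|\ln\sigma|/\sigma$, so that $K\ln\ell/\ell<\sigma$. The decomposition of Proposition B then has entropy per particle below $s_N(q-\delta)$. Therefore $q[\alpha]<q-\delta$, and $\bar C(t)<q$ for $t\ge t_\ell$. ∎

Our $T_K$ agrees with the usual definition by an infinitesimal coupling between replicas [7,12]. Let $Q(X,Y)=V^{-1}\int f_x(X)f_x(Y)\,dx$. Draw $X$ from $\mu$, and then $Y$ with weight $\mu(Y)e^{\epsilon NQ(X,Y)}$. Call $Q_\epsilon$ the mean overlap, and set $Q_+=\lim_{\epsilon\downarrow0}\limsup_NQ_\epsilon$. Then

$$Q_+^2\le q_K\le Q_+ .\tag{3}$$

Indeed, this law of $Y$ maximizes $\epsilon N\,\mathbb EQ-\mathbb ED(\nu_X\|\mu)$ over all conditional laws $\nu_X$. As a trial law, draw $Y$ from the valley of $X$. Its mean overlap is $q[\alpha]$ and its cost is $I(X;Y)\le S_c[\alpha]$. Thus $Q_\epsilon\ge q-s_N(q)/\epsilon$ for all $q$, which gives the right inequality.

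The trial law $\nu_X=\mu$ shows that the maximizer has $I(X;Y)\le\mathbb ED(\nu_X\|\mu)\le\epsilon N$. Taking $\alpha=Y$, we have $q[\alpha]\ge Q_\epsilon^2$ by Cauchy-Schwarz. So $s_N(Q_\epsilon^2)\le\epsilon$, which gives the left inequality.

For both propositions we use the forward-backward martingale method [13]. Let $\mathcal L$ be the generator and $\mathcal S$ its symmetric part. In the Langevin case $\mathcal S=\gamma(T\nabla_p^2-p\cdot\nabla_p)$. Itô's formula, applied to a smooth function $g$ along the stationary process and along its time reversal, gives

$$-2\int_0^t\mathcal Sg\,dt'=M_t+\hat M_t .\tag{4}$$

Here $M$ and $\hat M$ are martingales in the two time directions. Their quadratic variation is $2\gamma T\int|\nabla_pg|^2dt'$ in the Langevin case and $2T\int|\nabla g|^2dt'$ in the Brownian case. In the latter we also have $2[g(X_t)-g(X_0)]=M_t-\hat M_t$.

*Proof of Proposition A.* Put $F_\alpha(X)=V^{-1}\int\langle f_x\rangle_\alpha f_x(X)\,dx$, so that $|\nabla F_\alpha|^2\le K/N$. Fix $\alpha$ and let $\Phi=F_\alpha(X_t)-F_\alpha(X_0)$.

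For Brownian dynamics $2\Phi=M_t-\hat M_t$. For Langevin dynamics, (4) with $g=p\cdot\nabla F_\alpha$ gives $2\gamma\Phi=M_t+\hat M_t$. In both cases the quadratic variations are at most $Kt/N$. By Cauchy-Schwarz and the exponential martingale bound, in equilibrium

$$\ln\langle e^{\lambda\Phi}\rangle\le K\lambda^2t/N\qquad(\lambda\in\mathbb R).$$

For Newtonian dynamics, Jensen's inequality and stationarity give instead $\langle e^{\lambda\Phi}\rangle\le\langle e^{\lambda t\,p\cdot\nabla F_\alpha}\rangle\le e^{K\lambda^2t^2/N}$. In that case $t$ is replaced by $t^2$ in the error terms below.

The law of the trajectory started from $\mu_\alpha$, with Maxwellian momenta, has relative entropy $D(\mu_\alpha\|\mu)$ with respect to the stationary law. Hence $\lambda\langle\Phi\rangle_\alpha\le D(\mu_\alpha\|\mu)+K\lambda^2t/N$. Averaging over $\alpha$ and optimizing in $\lambda$,

$$\big|\mathbb E\,F_\alpha(X_t)-q[\alpha]\big|\le K\sqrt{ts}.$$

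Now average over times in $[0,t]$, and write $\bar f_x$ for the time average of $f_x$:

$$q[\alpha]-K\sqrt{ts}\le\frac1V\int dx\;\mathbb E\big[\langle f_x\rangle_\alpha\,\bar f_x\big]\le\frac{q[\alpha]+\bar C(t)}2 .\qquad∎$$

Proposition B takes more work, because the potential is singular and particle numbers are conserved. We first control close pairs, using a local version of the closest-pair argument familiar from stability proofs [14].

**Lemma 1.** *Take a cube of side $\lambda\ge1$ and $r\le1$. The probability that some particle in the cube has a neighbour closer than $r$ is at most $K\lambda^3e^{-cr^{-12}}$.*

*Proof.* Let $e_i=\sum_{j\ne i}v_{ij}$, and fix all particles except $i$. The points at distance at least $r_0=(3/8\pi\rho)^{1/3}$ from all of them fill at least half the volume, and the mean of $e_i$ over these points is at most $K$. Moving particle $i$ changes $W$ by at most $K$. By Jensen's inequality, the conditional density of $x_i$ is therefore at most $Ke^{-\beta e_i}/V$. So the mean number per unit volume of particles with $e_i\ge E$ is at most $Ke^{-\beta E}$.

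We may assume that $r$ is small. Let $r_i$ be the distance from $i$ to its nearest neighbour, and suppose $r_i<r$. For as long as possible, jump to a particle within distance $R$ whose nearest-neighbour distance is less than half the current one. After some $k\ge0$ jumps we stop at a particle $j$ within $kR$ of $i$, with $r_j<2^{-k}r$.

The particles within $R$ of $j$ are at mutual distances at least $r_j/2$, so there are at most $Kr_j^{-3}$ of them. Hence $e_j\ge cr_j^{-12}-Kr_j^{-3}\ge\frac c2r_j^{-12}$. The probability is thus at most $K\sum_{k\ge0}(\lambda+2kR)^3\exp(-c\,2^{12k}r^{-12})$. ∎

In particular, all moments of the number of particles in a unit cube are bounded uniformly in $N$.

We now construct the valleys. Let $\ell$ be large, and set

$$h=\ell^{-5},\qquad a=a_0(\ln\ell)^{-1/12},\qquad m=\ell^2(\ln\ell)^{5/4},$$

with $a_0$ a small constant. Changing $\ell$ and $h$ by factors of at most 2, we assume that $L/\ell$ and $\ell/h$ are integers. Tile the box by cubes of side $\ell$.

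Choose a smooth $\theta\ge0$ supported in $[-h,h]^3$, with $\sum_{z\in h\mathbb Z^3}\theta(x-z)=1$ and $|\nabla\theta|\le K/h$. Round each $x_i$ independently to a site $z_i\in h\mathbb Z^3$ with probability $\theta(x_i-z_i)$. We write $\Theta(\xi)=\prod_i\theta(\xi_i)$.

The label $\alpha$ records, for each species, the number of rounded particles in every cube and on every site within sup-distance $2R$ of the surface of a cube. A nonnegative integer variable with mean $n$ has entropy at most $(n+1)\ln(n+1)-n\ln n$. Each site therefore contributes at most $Kh^3\ln\ell$, and each cube total at most $K\ln\ell$. There are at most $K\ell^2/h^3$ recorded sites per cube. Since $I(X;\alpha)$ is at most the entropy of $\alpha$, we get $S_c[\alpha]/N\le K\ln\ell/\ell$, as required.

Fix a cube $\Lambda$ and a point $x\in\Lambda$, and let $\Lambda^+$ be $\Lambda$ enlarged by $2R$ on every side. The *pattern* $P$ is the unlabelled collection of rounded positions in $\Lambda^+$, with their species. Its *boundary data* $b$ consist of its part outside $\Lambda$ and the number of particles of each species in $\Lambda$. Note that $b$ is a function of $\alpha$.

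Call $P$ *good* if its particles are at mutual distances at least $a$ and number at most $(\ell/10a)^3$. Lemma 1 with $r=100a$ shows that, for small $a_0$, the pattern is good with probability at least $1-\ell^{-2}$. Let $U(P)$ be the energy of the particles of $P$ alone. On good patterns with data $b$, define the probability $\pi_b(P)\propto e^{-\beta U(P)}$, and put $f_b=\sum_P\pi_b(P)f_x(P)$. If there is no such pattern, put $f_b=0$.

Rounding changes little. Let the labelled configuration $z$ have a good pattern $P$. Move its particles in $\Lambda$ to points within distance 1 of $\Lambda$, keeping all particles of the pattern at least $a/3$ apart. Call the new configuration $y$ and the displaced pattern $P_y$. For $\xi$ in the support of $\Theta$,

$$U(y+\xi)-U(z+\xi)=U(P_y)-U(P)+O(1/\ell).\tag{5}$$

To see this, cancel the terms that involve no moved particle. What remains depends only on the $\xi_i$ of the at most $\ell^3a^{-3}$ particles of $P$. Its gradient in each of them is at most $Ka^{-16}$, while $|\xi_i|\le2h$.

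The probability of $z$ is $\int\mu(z+\xi)\Theta(\xi)\,d\xi$, and all good patterns with given $b$ have the same number of labellings. By (5), the law of $P$, given $b$ and given that $P$ is good, is $\pi_b(P)[1+O(1/\ell)]$. Also $f_x(X)=f_x(P)+O(1/\ell)$ when $P$ is good. It follows that

$$\big\|f_b-\mathbb E[f_x|b]\big\|\le K/\ell .\tag{6}$$

The next step is to rearrange the cube at a cost set by its surface rather than its volume. We use canonical paths, a method that gives surface-order bounds for lattice gases [15]. Particle conservation is handled by the Hobby-Rice theorem [16]: for any three integrable functions on an interval, there is a function with values $\pm1$ and at most three sign changes that is orthogonal to all of them.

A *move* takes one particle of a good pattern from one site of $\Lambda$ to another, and leaves the pattern good.

**Lemma 2.** *Any two good patterns $P,P'$ with data $b$ can be joined by a path of at most $\ell^K$ moves, in such a way that for every good $G$ with data $b$*

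$$\sum_{(P,P'):\ G\text{ on the path}}\pi_b(P)\pi_b(P')\le\ell^{Km}\,\pi_b(G).\tag{7}$$

*Proof.* We use two elementary facts.

(a) Among patterns with mutual distances at least $a$, adding or deleting a particle changes $U$ by at most $Ka^{-12}\le K\ln\ell$.

(b) The balls of radius $a$ around the particles of three good patterns cover less than half the sites of $\Lambda$. Hence two good patterns with the same $b$ and a symmetric difference of size $n$ can be joined by $n$ moves. One first parks each unmatched particle at a site at least $a$ away from both patterns and from the other parked particles. One then moves the parked particles to their final sites.

Cut $\Lambda$ into $k=\lfloor\ell\rfloor$ equal parallel slabs. Each holds at most $K\ell^2a^{-3}$ particles of a good pattern. Represent slab $j$ by the interval $(j-1,j)$. On it, let $d_A$ be the number of $A$ particles of $P'$ in the slab minus that of $P$, and define $d_B$ likewise. Both functions have zero integral over $[0,k]$.

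Suppose $d_A$ and $d_B$ have zero integral over a set $I$. The Hobby-Rice theorem, applied to $1_I$, $1_Id_A$ and $1_Id_B$, splits $I$ with three cuts into two sets of equal length with the same property. Start from $[0,k]$ and iterate to depth $n=\lceil\log_2k\rceil$. The final pieces have length at most 1.

Order these pieces as the leaves of the binary tree, and let $I_r$ be the union of the first $r$. The interior endpoints of $I_r$ are among the $3n$ cuts made along the branch to leaf $r$. Let $\Lambda_r$ be the union of the slabs wholly contained in $I_r$. The rest of $I_r$ lies in at most $3n$ slabs. Consequently:

- The sets $\Lambda_r$ increase from $\emptyset$ to $\Lambda$, by at most $3n+1$ slabs per step.
- Each $\Lambda_r$ has at most $6n$ interfaces with $\Lambda\setminus\Lambda_r$.
- For each species, the numbers of particles of $P$ and of $P'$ in $\Lambda_r$ differ by at most $Km$.

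Let $H_r$ equal $P'$ on $\Lambda_r$ and $P$ elsewhere. Let $H_r'$ equal $P$ on $\Lambda_r$ and $P'$ elsewhere. A superscript $\circ$ denotes deletion of the at most $Km$ particles of $\Lambda$ within $R$ of an interface. After this deletion all mutual distances are at least $a$, and no interaction term involves particles in both $\Lambda_r$ and $\Lambda\setminus\Lambda_r$. Since $P=P'$ outside $\Lambda$,

$$U(H_r^\circ)+U(H_r'^{\circ})=U(P^\circ)+U(P'^{\circ}).\tag{8}$$

Restore the particle numbers of $H_r^\circ$ and $H_r'^{\circ}$ by first deleting and then adding at most $Km$ particles. There is room for this by (b). We obtain good patterns $G_r,G_r'$ with data $b$, the first $G_r$ being $P$ and the last being $P'$. Join each $G_r$ to $G_{r+1}$ by at most $Km$ moves, again using (b). This defines the path.

If $G$ lies between $G_r$ and $G_{r+1}$, then (8) and (a) give

$$\pi_b(P)\pi_b(P')\le\ell^{Km}\,\pi_b(G)\,\pi_b(G_r').$$

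Given $G$ and $G_r'$, the pair $(P,P')$ is determined by $\Lambda_r$ and the symmetric differences $G\triangle H_r$ and $G_r'\triangle H_r'$. There are at most $2^k$ choices of $\Lambda_r$. Each difference has at most $Km$ elements, chosen among $\ell^K$ possibilities. Summing over $G_r'$ gives (7). ∎

We convert these paths into a vector field on configuration space. This step is what allows us to treat inertia. Write $\operatorname{div}_\mu J=\mu^{-1}\nabla\cdot(\mu J)$.

**Lemma 3.** *There is a Lipschitz vector field $J$ with $\|J\|+\|\nabla J\|\le\ell^{Km}$ and*

$$\big\|f_x-\mathbb E[f_b|X]-\operatorname{div}_\mu J\big\|\le K/\ell .\tag{9}$$

*Proof.* Carry out each move along the segment between its two sites. Whenever the segment crosses a ball of radius $a/3$ around another particle, replace the chord by a shortest arc on the sphere. These balls are disjoint. The curve has length at most $K\ell$, stays within $a$ of $\Lambda$, and keeps a distance $a/3$ from the other particles. Along it the energy of the pattern varies by at most $K\ln\ell$.

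Take a labelled $z$ with good pattern $P$, and a good $P'$ with the same $b$. Lemma 2 now provides a curve $z(\eta)$, $0\le\eta\le1$, ending at some $z'$ with pattern $P'$. For fixed $P,P'$, the map $z\mapsto z'$ is a bijection between the labelled configurations with these patterns. The same is true after each intermediate move. Set $\rho_z(\xi)=\mu(z+\xi)\Theta(\xi)$ and

$$\mu(X)J(X)=\sum_{z,P'}\pi_b(P')\,f_x(P)\int_0^1\dot z(\eta)\,\rho_z\big(X-z(\eta)\big)\,d\eta .$$

The divergence of the integrand is a total derivative in $\eta$, so

$$\nabla\cdot(\mu J)=\sum_{z,P'}\pi_b(P')\,f_x(P)\,\big[\rho_z(X-z)-\rho_z(X-z')\big].$$

In the first term, $\rho_z(X-z)=\mu(X)\Theta(X-z)$. In the second, (5) gives

$$\pi_b(P')\,\rho_z(X-z')=\pi_b(P)\,\mu(X)\,\Theta(X-z')\,[1+O(1/\ell)].$$

Summing the second term over $(z',P)$, we find

$$\operatorname{div}_\mu J=\mathbb E\big[1_{\rm good}\,(f_x(P)-f_b)\,\big|\,X\big]+O(1/\ell).$$

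This implies (9), since bad patterns have probability at most $\ell^{-2}$.

To bound $J$, group its terms by moves. Consider a move that starts from the pattern $G$. By (5), the ratio $\mu(z+X-z(\eta))/\mu(X)$ and its gradient are at most $\ell^K\pi_b(P)/\pi_b(G)$ on the support of $\Theta(X-z(\eta))$. By (7), the sum over all uses of this move by all pairs $(P,P')$ leaves a factor at most $\ell^{Km}$.

It remains to sum $\Theta$ over moves and over their labelled starting configurations. At given $X$ there are at most $\ell^K$ contributing choices of the moving particle and its two sites. The sum over the sites of the other particles is at most 1, because $\theta$ is a partition of unity. Hence $|J|\le\ell^{Km}$.

The same argument bounds the derivative of $J$ with respect to any $x_j$, since $\sum_z|\nabla\theta(x_j-z)|\le K/h$. This derivative vanishes when $x_j$ is farther than 1 from $\Lambda^+$, because the sum over $z_j$ then factors out and equals 1. The mean number of the other particles is at most $K\ell^3$. Thus $\|\nabla J\|\le\ell^{Km}$. ∎

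*Proof of Proposition B.* We claim that for $t\ge1$

$$\Big\|\frac1t\int_0^t\operatorname{div}_\mu J\,dt'\Big\|\le\frac K{\sqrt t}\big(\|J\|+\|\nabla J\|\big).\tag{10}$$

For Brownian dynamics, let $\phi=\operatorname{div}_\mu J$. By the spectral theorem and an integration by parts, the square of the left side is at most

$$\frac2t\,\sup_g\frac{\langle\phi g\rangle^2}{T\|\nabla g\|^2}\le\frac{2\|J\|^2}{Tt}.$$

For Langevin dynamics, first take $J$ smooth. Set $g_1=p\cdot J$ and $g_2=\sum_{k,l}(p_kp_l-T\delta_{kl})\partial_kJ_l$, where $k,l$ run over the $3N$ coordinates. Direct computation gives

$$T\operatorname{div}_\mu J=\mathcal Lg_1+\gamma g_1-g_2,\qquad\mathcal Sg_1=-\gamma g_1,\qquad\mathcal Sg_2=-2\gamma g_2 .$$

We also have $\|g_1\|^2=T\|J\|^2$, $\nabla_pg_1=J$ and $\|\nabla_pg_2\|^2\le4T\|\nabla J\|^2$. Itô's formula bounds the norm of $\int_0^t\mathcal Lg_1\,dt'$ by $K\sqrt t\,\|J\|$. Equation (4) bounds the time integrals of $g_1$ and $g_2$ by $K\sqrt t\,\|J\|$ and $K\sqrt t\,\|\nabla J\|$. This proves (10) for smooth $J$. The Lipschitz case follows by mollification, since $\nabla U\in L^2(\mu)$.

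Now $\ell^{Km}=\exp[K\ell^2(\ln\ell)^{9/4}]$, so the right side of (10) is below $1/\ell$ for $t\ge t_\ell$. Time averages and conditional expectations do not increase norms. Equations (9) and (6) therefore give

$$\sqrt{\bar C(t)}\le\|\mathbb E[f_x|b]\|+K/\ell\le\|\mathbb E[f_x|\alpha]\|+K/\ell .\tag{11}$$

Squaring and averaging over $x$ completes the proof. ∎

The proof also addresses the question of [8]. The average $q_\ell$ of $\|\mathbb E[f_x|b]\|^2$ over $x\in\Lambda$ is the point-to-set overlap of a cavity of side $\ell$, whose boundary is specified to precision $h$. By (11), $\bar C(t)\le q_\ell+K/\ell$ for $t\ge t_\ell$. By Proposition A, $\bar C(t)\ge q_\ell-K\sqrt{t\ln\ell/\ell}$. These are off-lattice versions of the two inequalities of [8]. The lower bound on $\tau$ loses a logarithm, and the exponent $\xi^3$ in the upper bound improves to $\xi^2\ln^3\xi$.

We return finally to the harmonic entropy of [1]. Let $Y=X-\xi$, where $\xi$ is Gaussian with variance $\Delta\le1$ per coordinate, and let $\alpha$ be $Y$ without its labels. Let $\mathcal M_Y$ be the Hessian of $U$ averaged over $X$ at given $Y$. Let $S_{liq}=-\langle\ln\mu\rangle-\ln(N_A!N_B!)$.

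**Proposition C.** *These valleys have $q[\alpha]\ge\langle f^2\rangle-K\Delta$ and*

$$S_c[\alpha]\le S_{liq}-\frac{3N}2\ln(2\pi eT)+\frac12\,\mathbb E\operatorname{Tr}\ln\Big(\mathcal M_Y+\frac T\Delta\Big)+2\Big\langle\sum_i{\sum_j}'e^{-r_{ij}^2/8\Delta}\Big\rangle .\tag{12}$$

*The primed sum runs over all particles of the species of $i$ in the periodically repeated configuration, other than $i$ itself.*

*Proof.* Since $f_x(Y)$ is a function of $\alpha$, we have $\langle f^2\rangle-q[\alpha]\le\|f(X)-f(Y)\|^2$. Moreover $|f(X)-f(Y)|\le K\sum_i|\xi_i|\,1(|x_i|\le R+|\xi_i|)$. At fixed $X$, the root mean square of this sum is at most $K\sqrt\Delta\sum_ie^{-|x_i|}$. Lemma 1 then gives the first claim.

Let $\varphi$ be the density of $\xi$. Let $g$ run over the permutations of like particles, combined with shifts of individual particles by periods. Computing the entropy of the pair $(X,\xi)$ in two ways gives

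$$I(X;\alpha)=S_{liq}-S(\xi|Y)+\mathbb E\ln\sum_g\frac{\varphi(gX-Y)}{\varphi(X-Y)} .$$

In the last term use $\ln\sum u_g\le2\ln\sum\sqrt{u_g}$, and then Jensen's inequality in $\xi$. This bounds it by $2\langle\ln\sum_ge^{-|gX-X|^2/8\Delta}\rangle$. The sum over $g$ is at most $\prod_i(1+\sum_j'e^{-r_{ij}^2/8\Delta})$, which yields the last term of (12).

Stam's inequality [17] states that a density on $\mathbb R^n$ with Fisher information matrix $\mathcal I$ has entropy at least $\frac n2\ln(2\pi e)-\frac12\ln\det\mathcal I$. Given $Y$, the density of $\xi$ is proportional to $e^{-\beta U(Y+\xi)}\varphi(\xi)$. Integration by parts gives $\mathcal I=\beta\mathcal M_Y+1/\Delta$, and (12) follows. ∎

For $W=0$, Hadamard's inequality and concavity bound the trace term in (12) by $\frac32\sum_{\nu=A,B}N_\nu\ln(\kappa_\nu+T/\Delta)$, where $\kappa_\nu=\frac13\sum_{\nu'}\rho_{\nu'}\int g_{\nu\nu'}\nabla^2v_{\nu\nu'}\,d^3r$. The bound then needs only the liquid free energy and $g(r)$, the same inputs as in [1]. Its two $\Delta$-dependent corrections are small when $\sqrt\Delta$ lies well above the vibration amplitude and well below the particle spacing. In that regime, by Proposition A, a small harmonic estimate of $S_c$ forces slow relaxation.

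These results have four limits.

- They do not give the numerical value of the common line, or prove that an ideal glass exists at $T>0$. A crystal or a phase-separated state can also have $q_K>0$. The line is a glass line only if such states are absent or suppressed by $W$.
- Our $T_0$ refers to structural relaxation. Sastry fitted the diffusion coefficient, and reports very similar values from relaxation times [4]. The distinction matters in principle, since for Brownian hard spheres self-diffusion persists at every activity [18].
- For Newtonian dynamics we prove only that a vanishing $S_c$ implies arrest.
- The constants are not optimized, so (2) constrains asymptotic laws rather than fits to data.

In conclusion, the three-dimensional LJ mixture with Brownian or Langevin dynamics is arrested precisely where its configurational entropy vanishes, and its nonergodicity parameter is a static quantity. It is therefore independent of the friction, in line with the insensitivity to the microscopic dynamics seen in simulations [19]. No sharp arrest can occur above $T_K$, and any asymptotic Adam-Gibbs law $\ln\tau\propto s^{-\psi}$ at a positive $T_K$ must have $\psi\le2$, the constants above being uniform on compact temperature intervals.

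---

[1] B. Coluzzi, G. Parisi and P. Verrocchio, *Comment on "Liquid Limits: The Glass Transition and Liquid-Gas Spinodal Boundaries of Metastable Liquids"*, arXiv (July 2000).

[2] W. Kob and H. C. Andersen, Phys. Rev. E **51**, 4626 (1995).

[3] M. Mézard and G. Parisi, Phys. Rev. Lett. **82**, 747 (1999).

[4] S. Sastry, Phys. Rev. Lett. **85**, 590 (2000).

[5] G. Adam and J. H. Gibbs, J. Chem. Phys. **43**, 139 (1965); T. R. Kirkpatrick, D. Thirumalai and P. G. Wolynes, Phys. Rev. A **40**, 1045 (1989); J.-P. Bouchaud and G. Biroli, J. Chem. Phys. **121**, 7347 (2004).

[6] H. Tanaka, Phys. Rev. Lett. **90**, 055701 (2003); M. Ozawa, C. Scalliet, A. Ninarello and L. Berthier, J. Chem. Phys. **151**, 084504 (2019).

[7] C. Cammarota, M. Ozawa and G. Tarjus, arXiv:2209.11049.

[8] A. Montanari and G. Semerjian, J. Stat. Phys. **125**, 23 (2006).

[9] S. Albeverio, Yu. G. Kondratiev and M. Röckner, J. Funct. Anal. **157**, 242 (1998).

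[10] N. Read, arXiv:2108.11849; I. Fraenkel, J. Kurchan and D. Levine, arXiv:2402.05081.

[11] F. H. Stillinger, J. Chem. Phys. **88**, 7818 (1988).

[12] S. Franz and G. Parisi, Phys. Rev. Lett. **79**, 2486 (1997); L. Berthier and D. Coslovich, Proc. Natl. Acad. Sci. USA **111**, 11668 (2014).

[13] T. J. Lyons and W. Zheng, Astérisque **157-158**, 249 (1988); see also C. Kipnis and S. R. S. Varadhan, Commun. Math. Phys. **104**, 1 (1986).

[14] A. G. Basuev, Teoret. Mat. Fiz. **37**, 130 (1978).

[15] M. Jerrum and A. Sinclair, SIAM J. Comput. **18**, 1149 (1989); N. Cancrini, F. Cesi and F. Martinelli, J. Stat. Phys. **95**, 215 (1999).

[16] C. R. Hobby and J. R. Rice, Proc. Amer. Math. Soc. **16**, 665 (1965).

[17] A. J. Stam, Inform. Control **2**, 101 (1959); A. Dembo, T. M. Cover and J. A. Thomas, IEEE Trans. Inf. Theory **37**, 1501 (1991).

[18] H. Osada, Probab. Theory Relat. Fields **112**, 53 (1998).

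[19] T. Gleim, W. Kob and K. Binder, Phys. Rev. Lett. **81**, 4404 (1998).
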